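# The computational cost of kernel two-sample testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to a logarithmic factor, how many kernel evaluations are needed for inference on the maximum mean discrepancy (MMD). With $n$ observations, the complete $U$-statistic detects discrepancies of the optimal order $n^{-1/2}$ at quadratic cost. Incomplete $U$-statistics with $N$ terms guarantee only the order $n^{-1/2}+N^{-1/4}$, and existing improvements use additional structure of the kernel or the distributions. We construct a multilevel randomized incomplete $U$-statistic that attains $n^{-1/2}+N^{-3/8}$ for every bounded kernel and every pair of distributions, with $N$ kernel evaluations and $O(N)$ arithmetic operations. Minimax optimal estimation and testing are therefore always possible in time $O(n^{4/3})$, and the test has its nominal level in finite samples. We also prove that no procedure with $N$ kernel evaluations, even adaptively chosen ones, improves on this rate by more than a logarithmic factor. In particular, the exponent $4/3$ cannot be lowered.

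## 1. Introduction

Let $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$ be independent observations in a space $S$. Let $\kappa(x,y)=\langle\phi(x),\phi(y)\rangle$ be a kernel, where $\phi$ is a measurable map into the unit ball of a separable Hilbert space. We are interested in estimating
$$
\mathrm{MMD}(P,Q)=\|\mathbb E\phi(X_1)-\mathbb E\phi(Y_1)\|
$$
and in testing $P=Q$ against $\mathrm{MMD}(P,Q)\ge\varepsilon$. The standard procedures [13] use a $U$-statistic of order two with kernel
$$
h(i,j)=\langle v_i,v_j\rangle,\qquad v_i=\{\phi(X_i)-\phi(Y_i)\}/2. \tag{1.1}
$$
They achieve accuracy of order $n^{-1/2}$, which is minimax optimal [21].

The price is about $n^2$ evaluations of $\kappa$. A general remedy is the randomized incomplete $U$-statistic studied by Chen and Kato [8], which keeps only $N$ random terms. Their analysis rests on the fact that this statistic equals the complete one plus an error made of terms that are independent and centered given the data. This error adds $\mathrm{Var}(h)/N$ to the variance. For the MMD the addition is costly, because the $U$-statistic estimates the *square* of the target. The accuracy becomes $n^{-1/2}+N^{-1/4}$, so the optimal rate still requires $N\asymp n^2$.

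This raises the question of whether the quadratic cost can be avoided for arbitrary kernels and distributions, and if so, what the smallest cost is. We show that the best accuracy available from $N$ kernel evaluations is
$$
n^{-1/2}+N^{-3/8},
$$
up to a factor $(\log n)^{3/2}$ in the second term.

Our first contribution is a statistic attaining this rate without any logarithmic loss. We apply the randomization principle of [8] to pieces of $h$. A random recursion splits $h$ into levels, in such a way that levels that are more expensive to evaluate have smaller variance. Each level receives its own sparse random design. The sampling errors are conditionally independent, so their variances add, and the sum is controlled by a telescoping identity.

Our second contribution is the lower bound. It covers every procedure that learns about the kernel by evaluating it, including those that choose each evaluation after seeing the previous ones.

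### 1.1. Existing literature

Incomplete $U$-statistics go back to Blom [3]. Distributional approximations for their randomized versions are developed in [8, 15]; these papers do not ask which accuracy is achievable under a given budget. In two-sample testing, incomplete designs underlie the linear-time test [13], the block test [22], and the tests of Schrab, Kim, Guedj and Gretton [18], who quantify the resulting loss of power.

The closest earlier results recover the optimal rate at subquadratic cost under further conditions. Domingo-Enrich, Dwivedi and Mackey [11] obtain near-linear time by compressing the samples, for suitable kernels and light-tailed distributions. Carrell et al. [6] relate the quality of such compression to approximate low rank. Chatalic et al. [7] use Nyström approximation, with savings governed by eigenvalue decay. Choi and Kim [9] use random Fourier features, and obtain subquadratic cost for translation-invariant kernels over restricted classes of distributions. We know of no earlier guarantee better than $n^{-1/2}+N^{-1/4}$ that holds for all bounded kernels and all distributions, and of no superlinear lower bound on the cost of the optimal rate. Fast methods for summing a kernel matrix [1] concern nonnegative terms, whereas the difficulty here comes from cancellation.

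Several of our tools are borrowed. The recursion is a form of the randomized Kaczmarz iteration [20]. Removing a low-rank part before sampling is the idea of Hutch++ [16], and the allocation across levels follows multilevel Monte Carlo [12]. Sample splitting and self-normalization are as in the cross-MMD test [19].

The lower bound uses Wishart matrices. Their entries are compared with independent Gaussians in [5], and on a fixed set of positions in [4]. We need a different comparison, on a set of positions that depends on the matrix. Adaptivity is also a known obstacle in other entry-query problems, such as the one in [14]. We perturb the matrix in two opposite directions, as in Pfister's proof of the Mermin–Wagner theorem [17], and use a level-set argument in the spirit of [2].

### 1.2. Organization

Section 2 constructs the statistic, and Section 3 states its guarantees. Section 4 gives the lower bound, and Section 5 discusses the scope of the results. Proofs are in Appendix A.

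### 1.3. Notation

The letters $c,C$ denote positive universal constants. We write $z\otimes z$ for the operator $u\mapsto\langle z,u\rangle z$. For a matrix $\Lambda$, its $i$-th row is $\Lambda_i$, its Frobenius and operator norms are $\|\Lambda\|_F$ and $\|\Lambda\|_{\rm op}$, and $\langle\Lambda,M\rangle=\sum_{i,j}\Lambda_{ij}M_{ij}$. Expectation given the observations is $\mathbb E_{\mid\mathcal D}$. We put $\theta=\|\mathbb Ev_1\|^2=\mathrm{MMD}(P,Q)^2/4$. Throughout, $n\ge2$. In Sections 2 and 3 we take $n$ even, discarding one pair if necessary.

## 2. Multilevel randomized incomplete $U$-statistics

Split $\{1,\dots,n\}$ into halves $I_1,I_2$, and let $a$ and $b$ be the averages of $v_i$ over $I_1$ and $I_2$. The complete statistic that we approximate is
$$
U_n=\langle a,b\rangle=\frac4{n^2}\sum_{i\in I_1}\sum_{j\in I_2}h(i,j),
$$
which is unbiased for $\theta$. Note that $\|v_i\|\le1$ and that one value of $h$ costs four evaluations of $\kappa$. Fix an integer $L\ge0$ such that
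$$
\nu:=2^{3L/2}\le n/2 .
$$
All random indices below are independent of each other and of the data.

### 2.1. Random decomposition of the kernel

Draw $z_1,z_2,\dots$ uniformly with replacement from $v_1,\dots,v_n$, and set
$$
R_0=I,\qquad R_t=(I-z_t\otimes z_t)R_{t-1}.
$$
Let $\tau_0=0$, and let $\tau_\ell$ be uniform on the integers in $[2^{\ell-1},2^\ell)$ for $1\le\ell\le L$. Define
$$
\Delta_\ell=R_{\tau_\ell}-R_{\tau_{\ell+1}}\quad(0\le\ell<L),\qquad \Delta_L=R_{\tau_L}.
$$
Since $\sum_\ell\Delta_\ell=I$, the kernels $h_\ell(i,j)=\langle v_i,\Delta_\ell v_j\rangle$ add up to $h$.

### 2.2. Sampling with replacement

Let $n_\ell=\lceil\nu2^{-\ell/2}\rceil$. At level $\ell$, draw $n_\ell$ indices from $I_1$ and $n_\ell$ indices from $I_2$, uniformly with replacement. Let $A_\ell$ and $B_\ell$ be the corresponding averages of the $v_i$, and let $Z_{i\ell}$ be the number of times that $i\in I_1$ is drawn. Our statistic is
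$$
U'=\sum_{\ell=0}^L\langle A_\ell,\Delta_\ell B_\ell\rangle=\sum_{i\in I_1}\zeta_i,
\qquad
\zeta_i=\sum_{\ell=0}^L\frac{Z_{i\ell}}{n_\ell}\langle v_i,\Delta_\ell B_\ell\rangle .
$$
Its $\ell$-th term is the incomplete $U$-statistic of $h_\ell$ over $n_\ell^2$ random pairs. We also put $\hat\sigma^2=\sum_{i\in I_1}\zeta_i^2$.

### 2.3. Computation

No explicit features are needed. We have $R_tB_\ell=B_\ell-\sum_{j\le t}c_jz_j$, where
$$
c_j=\langle z_j,B_\ell\rangle-\sum_{i<j}c_i\langle z_j,z_i\rangle .
$$
For $\ell<L$ this gives $\Delta_\ell B_\ell=\sum_{\tau_\ell<j\le\tau_{\ell+1}}c_jz_j$. Computing the coefficients, and then $\langle v_i,\Delta_\ell B_\ell\rangle$ for all sampled $i$, takes $O(n_\ell2^\ell+4^\ell)$ values of $h$ and arithmetic operations. The last level needs a further $n_L^2=4^L$ values. Summing over $\ell$, the cost of $U'$ and $\hat\sigma$ is
$$
O(4^L)=O(\nu^{4/3}). \tag{2.1}
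$$
The index pairs at which $\kappa$ is evaluated are all chosen in advance.

## 3. Upper bounds

The first theorem concerns the randomization alone. It holds for any vectors $v_1,\dots,v_n$ in the unit ball.

**Theorem 3.1** (Approximation of the complete statistic). *We have $\mathbb E_{\mid\mathcal D}U'=U_n$ and*
$$
\mathbb E_{\mid\mathcal D}(U'-U_n)^2\le\frac{12(\|a\|^2+\|b\|^2)}{\nu}+\frac{12}{\nu^2}.
$$

This has the form of the variance bound for a complete statistic based on $\nu$ observations, whose cost would be of order $\nu^2$.

**Theorem 3.2** (Estimation and testing). *The following hold for all $\kappa$, $P$ and $Q$.*

*(i) The estimator $\widehat{\mathrm{MMD}}=2\sqrt{\max(U',0)}$ satisfies*
$$
\mathbb E\{\widehat{\mathrm{MMD}}-\mathrm{MMD}(P,Q)\}^2\le252/\nu .
$$

*(ii) Let $\alpha,\beta\in(0,1)$. The test that rejects when $U'>\hat\sigma\sqrt{2\log(1/\alpha)}$ has level $\alpha$ under $P=Q$. It has power at least $1-\beta$ whenever*
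$$
\mathrm{MMD}(P,Q)^2\ge\frac{2400\log(e/\alpha)}{\beta\nu}.
$$

**Remark 3.1** (Comments on the budget). Given a budget $N\ge C$, take the largest $L$ allowed by (2.1) and by $\nu\le n/2$. Then $\nu\ge c\min(n,N^{3/4})$, and the accuracy is $O(n^{-1/2}+N^{-3/8})$. A linear budget gives $n^{-3/8}$ in place of the usual $n^{-1/4}$. A budget of order $n^{4/3}$ gives the minimax rate.

**Remark 3.2** (Independence testing). Part (i) uses only that the $v_i$ are i.i.d. in the unit ball, and part (ii) uses in addition that they are symmetric under the null. For paired data with feature maps $\phi,\psi$ into unit balls, one may take
$$
v_i=\tfrac14\{\phi(X_{2i-1})-\phi(X_{2i})\}\otimes\{\psi(Y_{2i-1})-\psi(Y_{2i})\}
$$
in the tensor product space. Then $4\theta$ is the Hilbert–Schmidt independence criterion, and $v_i$ is symmetric under independence. The same guarantees and the same cost follow.

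## 4. Lower bounds

A *procedure with budget $N$* knows $S$ and the observations, and has access to $\kappa$ through at most $N$ evaluations. It may evaluate $\kappa$ at any pair of points of $S$, chosen using earlier answers and independent randomness. Its other computations are unrestricted.

Let $e(n,N)$ be the infimum, over estimators with budget $N$, of the worst-case root mean squared error for $\mathrm{MMD}(P,Q)$. Let $\rho(n,N)$ be the infimum of those $\varepsilon$ for which some test with budget $N$ has worst-case type I and type II errors summing to at most $1/2$. Here the null is $P=Q$ and the alternative is $\mathrm{MMD}(P,Q)\ge\varepsilon$. Worst cases are over all $S,\kappa,P,Q$ as in Section 1.

**Theorem 4.1** (Lower bound for adaptive procedures). *For all $n\ge2$ and $N\ge1$,*
$$
\rho(n,N)\ge c\left\{n^{-1/2}+\frac{N^{-3/8}}{(\log n)^{3/2}}\right\}.
$$

Thresholding an estimator and applying Chebyshev's inequality gives $\rho\le4e$. Together with Remark 3.1 and the bound $\mathrm{MMD}\le2$, this yields the following.

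**Corollary 4.2** (Optimal trade-off). *For all $n\ge2$ and $N\ge1$,*
$$
c\left\{n^{-1/2}+\frac{N^{-3/8}}{(\log n)^{3/2}}\right\}\le\rho(n,N)\le4e(n,N)\le C\{n^{-1/2}+N^{-3/8}\}.
$$
*Thus, for accuracy $O(n^{-1/2})$ in either problem, $O(n^{4/3})$ evaluations suffice and $\Omega(n^{4/3}/\log^4n)$ are necessary.*

**Remark 4.1** (Comments on the exponent). The following heuristic explains the rate. Inner products of random unit vectors in $\mathbb R^D$ have size $D^{-1/2}$. Detecting a shift of size $\varepsilon^2$ in them by averaging takes $1/(D\varepsilon^4)$ evaluations. Removing the noise by exploiting its low rank takes about $D^2$. The two costs agree at $D=\varepsilon^{-4/3}$, where both equal $\varepsilon^{-8/3}$.

## 5. Discussions

The worst-case cost of rate-optimal inference on the MMD is $n^{4/3}$, up to logarithmic factors. We have not determined whether the logarithmic factor in Theorem 4.1 can be removed, and the numerical constants in Section 3 are not optimized. The lower bound concerns procedures that access an arbitrary kernel through evaluations. It does not exclude faster methods for particular kernels, such as those in Section 1.1. It does show that near-linear cost requires some further assumption or some other form of access.

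## Appendix A. Proofs

### A.1. A preliminary lemma

Put $|u|_n^2=n^{-1}\sum_{i=1}^n\langle v_i,u\rangle^2$.

**Lemma A.1.** *For every vector $u$ determined by the data,*
$$
\sum_{\ell=0}^L2^\ell\,\mathbb E_{\mid\mathcal D}|\Delta_\ell u|_n^2\le6\|u\|^2 .
$$
*The same bound holds for the adjoints $\Delta_\ell^*$.*

*Proof.* Since $\|z_{t+1}\|\le1$,
$$
\|R_tu\|^2-\|R_{t+1}u\|^2=(2-\|z_{t+1}\|^2)\langle z_{t+1},R_tu\rangle^2\ge\langle z_{t+1},R_tu\rangle^2 .
$$
Taking expectations and summing gives $\sum_{t\ge0}\mathbb E_{\mid\mathcal D}|R_tu|_n^2\le\|u\|^2$. This also holds for $R_t^*$, which has the same conditional law as $R_t$ for each $t$. By the choice of $\tau_\ell$,
$$
\sum_\ell2^\ell\,\mathbb E_{\mid\mathcal D}|R_{\tau_\ell}u|_n^2\le2\|u\|^2,
$$
and likewise for the adjoints. The inequality $|x-y|_n^2\le2|x|_n^2+2|y|_n^2$ now gives the constant $4+2$. ∎

### A.2. Proofs for Section 3

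*Proof of Theorem 3.1.* Let $\mathcal F$ be generated by the data, the $z_t$ and the $\tau_\ell$. Given $\mathcal F$, the terms $\langle A_\ell,\Delta_\ell B_\ell\rangle$ are independent. Their means $\langle a,\Delta_\ell b\rangle$ add up to $U_n$.

Expand each term around $(a,b)$. The two linear parts and the bilinear part are uncorrelated. An average of nonnegative numbers over $I_1$ or $I_2$ is at most twice the average over all indices. Therefore
$$
\mathrm{Var}(\langle A_\ell,\Delta_\ell B_\ell\rangle\mid\mathcal F)
\le\frac{2|\Delta_\ell b|_n^2+2|\Delta_\ell^*a|_n^2}{n_\ell}
+\frac{2}{n_\ell^2|I_2|}\sum_{j\in I_2}|\Delta_\ell v_j|_n^2 .
$$
We have $1/n_\ell\le2^\ell/\nu$ and $1/n_\ell^2\le2^\ell/\nu^2$. Summing over $\ell$ and applying Lemma A.1 completes the proof. ∎

*Proof of Theorem 3.2.* (i) Since $|I_1|=|I_2|\ge\nu$, both $\mathbb E\|a\|^2$ and $\mathbb E\|b\|^2$ are at most $\theta+1/\nu$, and $\mathrm{Var}(U_n)\le2\theta/\nu+1/\nu^2$. Theorem 3.1 gives
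$$
\mathbb E(U'-\theta)^2\le26\theta/\nu+37/\nu^2. \tag{A.1}
$$
The quantity $(\sqrt{\max(U',0)}-\sqrt\theta)^2$ is bounded by $|U'-\theta|$ and, if $\theta>0$, by $(U'-\theta)^2/\theta$. Use the first bound when $\theta<1/\nu$ and the second otherwise. In both cases the expectation is at most $63/\nu$, which proves (i).

(ii) Suppose that $P=Q$. Exchanging $X_i$ and $Y_i$ for one $i\in I_1$ preserves the law of the data and replaces $v_i$ by $-v_i$. It leaves every $\Delta_\ell$ and $B_\ell$ unchanged. It therefore changes the sign of $\zeta_i$ and fixes the other $\zeta_j$. So $(\zeta_i)$ has the law of $(\epsilon_i\zeta_i)$ for independent random signs $\epsilon_i$. Hoeffding's inequality, applied given $(\zeta_i)$, proves the level.

For the power, note that $\mathbb E[\zeta_i\mid\mathcal F]=\langle v_i,b\rangle/|I_1|$. Since $n_\ell\le|I_1|$, we also have $\mathbb E(Z_{i\ell}/n_\ell)^2\le2/(n_\ell|I_1|)$. Conditional independence of the levels gives
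$$
\mathbb E[\hat\sigma^2\mid\mathcal F]\le\frac{\|b\|^2}{\nu}
+\sum_\ell\frac4{n_\ell}\Big\{|\Delta_\ell b|_n^2+\frac1{n_\ell|I_2|}\sum_{j\in I_2}|\Delta_\ell v_j|_n^2\Big\}.
$$
By Lemma A.1, $\mathbb E\hat\sigma^2\le25\theta/\nu+49/\nu^2$.

If the test does not reject, then $U'\le\theta/2$ or $8\hat\sigma^2\log(1/\alpha)>\theta^2$. When $\nu\theta\ge1$, Markov's inequality and (A.1) bound the probability of this by $\{252+592\log(1/\alpha)\}/(\nu\theta)$. This is at most $\beta$ under the stated condition. ∎

### A.3. Construction and proof sketch for Theorem 4.1

Let $m$ be larger than a universal constant, and put
$$
k=\lceil\sqrt{2N}\rceil,\qquad w=\lceil C_0\log m\rceil,\qquad D_0=D_1=128kw^5,
$$
where $C_0$ is a large universal constant. For $r\ge1$ let $D_{r+1}=D_r^2/(64kw^5)$. Let $\bar r$ be the first $r\ge1$ with $D_r\ge m^3$. Since $D_r=64kw^5\cdot2^{2^{r-1}}$, we have $\bar r\le C\log\log m$.

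We use independent *layers* $0,\dots,\bar r$.

- For $r<\bar r$, layer $r$ consists of i.i.d. vectors $g_1^r,\dots,g_m^r\sim N(0,I/D_r)$ in $\mathbb R^{D_r}$, with Gram matrix $W^r$. Layer $0$ contains one more such vector, $g_*^0$.
- Layer $\bar r$ is a symmetric $m\times m$ matrix $G$ with zero diagonal and i.i.d. $N(0,1/D_{\bar r})$ entries above it.

Write $\omega$ for all these variables, and define
$$
\Xi_{ij}(\omega)=\sum_{r<\bar r}W^r_{ij}+G_{ij},\qquad1\le i\ne j\le m .
$$
An *algorithm* is a deterministic measurable rule that adaptively reads at most $N$ off-diagonal entries of a symmetric array and outputs $0$ or $1$.

**Proposition A.2.** *There is $\eta\in(0,1]$ with $\eta\ge cN^{-3/4}(\log m)^{-5/2}$ such that, for every $s\in\{\pm1\}^m$ and every algorithm $\mathcal A$,*
$$
\mathbb P\{\mathcal A(\Xi)=1\}+\mathbb P\{\mathcal A(\Xi+\eta ss^T)=0\}\ge0.85 .
$$

The plan is to move $\omega$ so that every entry that was read changes by the required amount. Each layer produces most of the change by a linear map and passes a smaller residual to the next layer. The logarithm of the resulting likelihood ratio has a linear and a quadratic part. The linear parts nearly cancel between two opposite moves. The quadratic part at one layer involves the linear part at the next, so we bound both by backward induction. Indices that are read very often are moved separately, in layer $0$.

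### A.4. Proof of Proposition A.2

Let $\delta_r=\sqrt{kw/D_r}\le1/2$. Let $\mathcal G$ be the event that, in each layer $r<\bar r$, the Gram matrix of every set of at most $3k$ vectors is within $\delta_r$ of the identity in operator norm.

By [10, Theorem II.13], for $p\le D$, the singular values of a $D\times p$ matrix with i.i.d. $N(0,1/D)$ entries lie within $(\sqrt p+t)/\sqrt D$ of $1$ with probability at least $1-2e^{-t^2/2}$. Take $t=\sqrt{kw}/6$ and a union bound over at most $\bar r(m+2)^{3k}$ sets. For large $C_0$ this gives $\mathbb P(\mathcal G)\ge1-1/m$.

Let $E$ be a graph on $\{1,\dots,m\}$ with at most $N$ edges. Call a vertex *heavy* if its degree exceeds $k$, and *light* otherwise. There are at most $2N/k\le k$ heavy vertices. Let $\Pi_EM$ be the matrix $M$ with all entries $(i,j)$ such that $\{i,j\}\notin E$ set to zero. A matrix $\Lambda$, not necessarily symmetric, is *$(E,r)$-admissible* if $\Pi_E\Lambda=\Lambda$, its heavy rows vanish, and $\|\Lambda_i\|^2\le w/D_r$ for all $i$.

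**Step 1: Moves for a fixed graph.** Fix $E$, $1\le r\le\bar r$, and an $(E,r)$-admissible $\Lambda$. On $\mathcal G$ we construct a map $T_r$ that changes only the layers $r,\dots,\bar r$, and a weight $J_r(\Lambda)>0$, such that
$$
\Xi_{ij}(T_r\omega)=\Xi_{ij}(\omega)+\Lambda_{ij}+\Lambda_{ji}\qquad(\{i,j\}\in E), \tag{A.2}
$$
$$
\mathbb E_{\ge r}[f(T_r\omega)J_r(\Lambda)\mathbf 1_{\mathcal G}]\le\mathbb E_{\ge r}f(\omega)\qquad(f\ge0). \tag{A.3}
$$
Here $\mathbb E_{\ge r}$ integrates the layers $r,\dots,\bar r$ and holds the others fixed.

For $r=\bar r$, replace $G$ by $G+\Lambda+\Lambda^T$. Let $J_{\bar r}$ be the Gaussian density at the new point divided by that at the old point. Then (A.2) and (A.3) hold, and
$$
\log J_{\bar r}(\Lambda)\ge\Theta_{\bar r}(\Lambda)-D_{\bar r}\|\Lambda\|_F^2,\qquad\Theta_{\bar r}(\Lambda):=-D_{\bar r}\langle G,\Lambda\rangle. \tag{A.4}
$$

For $r<\bar r$ we need to split a rank-one matrix. Given $u\in\mathbb R^m$, let $x^t_i=\mathrm{sign}(u_i)\mathbf 1\{|u_i|>t\}$ and
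$$
\Psi(u)=\iint_{0<t<t'}x^t(x^{t'})^T\,dt\,dt' .
$$
Then $\Psi(u)+\Psi(u)^T=uu^T$ and $|\Psi(u)_{ij}|\le|u_iu_j|$. For a matrix $d$ with $m$ rows, let $\Psi(d)$ be the sum of $\Psi(u)$ over its columns $u$. Thus $\Psi(d)+\Psi(d)^T=dd^T$ and $|\Psi(d)_{ij}|\le\|d_i\|\|d_j\|$.

Let $g$ be the matrix with rows $g_i^r$. Replace $g$ by $g+d$, where $d=\Lambda g$, and put
$$
\Lambda'=-\Pi_E\{\Lambda(W^r-I)+\Psi(d)\}.
$$
On an edge $\{i,j\}$, the entry $W^r_{ij}$ increases by exactly $\Lambda_{ij}+\Lambda_{ji}-\Lambda'_{ij}-\Lambda'_{ji}$.

The heavy rows of $d$ and $\Lambda'$ vanish. A light vertex $i$ has at most $k$ neighbors, so on $\mathcal G$,
$$
\|d_i\|^2\le\tfrac32\|\Lambda_i\|^2,\qquad
\|\Lambda_i'\|\le\delta_r\|\Lambda_i\|+\|d_i\|\sqrt{\frac{3kw}{2D_r}}\le\tfrac52\delta_r\|\Lambda_i\| .
$$
By the definition of $D_{r+1}$,
$$
4D_{r+1}\|\Lambda_i'\|^2\le D_r\|\Lambda_i\|^2. \tag{A.5}
$$
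In particular, $\Lambda'$ is $(E,r+1)$-admissible. Apply the move for $\Lambda'$ to the later layers. This defines $T_r$ and gives (A.2).

Every row of $\Lambda$ has $\ell^1$-norm at most $\delta_r\le1/2$, so its spectral radius is at most $1/2$. With $p_r$ the density of $g$, define
$$
J_r(\Lambda)=\frac{p_r((I+\Lambda)g)}{p_r(g)}\det(I+\Lambda)^{D_r}J_{r+1}(\Lambda').
$$
To obtain (A.3), first integrate the later layers with $g$ fixed, and then make the linear change of variables $g\mapsto(I+\Lambda)g$.

We have $\operatorname{tr}\Lambda=0$. Schur's inequality for the eigenvalues gives $|\operatorname{tr}\Lambda^p|\le2^{2-p}\|\Lambda\|_F^2$ for $p\ge2$. Hence $\log\det(I+\Lambda)\ge-\|\Lambda\|_F^2$, and
$$
\log J_r(\Lambda)\ge-D_r\langle W^r,\Lambda\rangle-\tfrac74D_r\|\Lambda\|_F^2+\log J_{r+1}(\Lambda'). \tag{A.6}
$$
Finally, define the linear functionals
$$
\Theta_r(\Lambda)=-D_r\langle W^r,\Lambda\rangle-\Theta_{r+1}\big(\Pi_E\{\Lambda(W^r-I)\}\big).
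$$

**Step 2: An exponential inequality under adaptivity.** Fix any algorithm. From now on, $E=E(\omega)$ is the graph of entries that it reads on input $\Xi(\omega)$. Let $\mathcal G_r\subset\mathcal G$ be the event on which
$$
\log J_r(\Lambda)\ge\Theta_r(\Lambda)-4D_r\|\Lambda\|_F^2\quad\text{for all }(E,r)\text{-admissible }\Lambda. \tag{A.7}
$$
We claim that, for every deterministic matrix $M$ and every $t>0$,
$$
\mathbb P\big\{\mathcal G_r,\ \Pi_EM\text{ is }(E,r)\text{-admissible},\ \Theta_r(\Pi_EM)>4D_r\|\Pi_EM\|_F^2+t\big\}\le e^{-t}. \tag{A.8}
$$

For a fixed graph $E'$, let $f_{E'}(\omega)$ indicate that the algorithm reads exactly $E'$ on input $\Xi(\omega)-M-M^T$. Then $\sum_{E'}f_{E'}=1$. Suppose that $\Pi_{E'}M$ is admissible, and let $T_r$ be its move. By (A.2), the array $\Xi(T_r\omega)-M-M^T$ agrees with $\Xi(\omega)$ on $E'$. If $E(\omega)=E'$, the algorithm therefore has the same run on both arrays, and $f_{E'}(T_r\omega)=1$.

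Apply (A.3) to $f_{E'}$ and sum over $E'$. This gives
$$
\mathbb E\big[J_r(\Pi_EM)\,\mathbf 1\{\mathcal G,\ \Pi_EM\text{ admissible}\}\big]\le1 .
$$
Markov's inequality and (A.7) prove (A.8).

**Step 3: Bounding $\Theta_r$ on the quadratic residual.** We show that on $\mathcal G_r$, outside an event of probability at most $1/m$,
$$
|\Theta_r(\Pi_E\Psi(u))|\le5w^{5/2}\sqrt{kD_r}\,\|u\|^2 \tag{A.9}
$$
for all $u$ supported on light vertices.

For $x\in\{0,\pm1\}^m$, write $|x|$ for the size of its support. Apply (A.8) with
$$
M=\sqrt{w/(pD_r)}\,xy^T,\qquad t=(|x|+|y|)w,
$$
for all nonzero $x,y\in\{0,\pm1\}^m$ and all $p\in\{1,2,4,\dots\}$ with $p\le2m$. There are at most $(2m)^j$ vectors with support size $j$. For large $C_0$, the exceptional probabilities thus add up to at most $1/m$. We work outside these exceptional events.

Suppose that $x$ is supported on light vertices, each with at most $p$ neighbors in the support of $y$. Then $\Pi_EM$ is admissible and $D_r\|\Pi_EM\|_F^2\le|x|w$. Using both $x$ and $-x$, we obtain
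$$
|\Theta_r(\Pi_E(xy^T))|\le(5|x|+|y|)\sqrt{pwD_r}. \tag{A.10}
$$

Now let $x$ and $y$ both be supported on light vertices, with $|x|\ge|y|$. Let $x^{(p)}$ be the restriction of $x$ to those vertices whose number of neighbors in the support of $y$ lies in $(p/2,p]$. Vertices with no such neighbor contribute nothing. At most $w$ of the vectors $x^{(p)}$ are nonzero, and each of these has $p\le2k$. Counting edges gives $p|x^{(p)}|\le2k|y|$. Hence both $|x^{(p)}|\sqrt p$ and $|y|\sqrt p$ are at most $\sqrt{2k|x||y|}$. Summing (A.10) over $p$ yields
$$
|\Theta_r(\Pi_E(xy^T))|\le9w^{3/2}\sqrt{kD_r|x||y|}.
$$

This applies to the integrand defining $\Psi(u)$, because $|x^t|\ge|x^{t'}|$ for $t<t'$. If $u_1^*\ge u_2^*\ge\cdots$ are the ordered values of $|u_i|$, then
$$
\int_0^\infty\sqrt{|x^t|}\,dt=\sum_ju_j^*\big(\sqrt j-\sqrt{j-1}\big)\le\|u\|\Big(\sum_{j\le m}\frac1j\Big)^{1/2}\le\sqrt w\,\|u\|.
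$$
Integrating over $t<t'$ proves (A.9).

**Step 4: Backward induction.** By (A.4), $\mathcal G_{\bar r}=\mathcal G$. Let $1\le r<\bar r$, and suppose that (A.7) and (A.9) hold at layer $r+1$. Let $\Lambda$ be $(E,r)$-admissible, with $d$ and $\Lambda'$ as in Step 1. Summing (A.9) over the columns of $d$ gives
$$
|\Theta_{r+1}(\Pi_E\Psi(d))|\le5w^{5/2}\sqrt{kD_{r+1}}\cdot\tfrac32\|\Lambda\|_F^2\le D_r\|\Lambda\|_F^2 .
$$
Combining this with (A.5), (A.6) and (A.7) for $\Lambda'$, we get
$$
\log J_r(\Lambda)\ge\Theta_r(\Lambda)-(\tfrac74+1+1)D_r\|\Lambda\|_F^2 .
$$
So (A.7) holds at layer $r$. Each step loses probability at most $1/m$, and therefore
$$
\mathbb P(\mathcal G_1)\ge1-\bar r/m. \tag{A.11}
$$

**Step 5: Heavy vertices.** Write $D=D_0=D_1$ and $g_i=g_i^0$, and put
$$
\xi=(15000Dk^2)^{-1/2},\qquad\eta_\pm=\pm2\xi+2k\xi^2,\qquad\eta=\eta_+-\eta_-=4\xi .
$$
Then $|\eta_\pm|\le3\xi$, and $\eta$ has the size required in the proposition.

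Fix a graph $E$ with heavy set $H$, and let $W_H$ be the Gram matrix of $(g_j)_{j\in H}$. Assume $W_H\succeq I/2$, which holds on $\mathcal G$. The shortest vector $u_0$ with $\langle u_0,g_j\rangle=s_j$ for all $j\in H$ has squared norm
$$
q=s_H^TW_H^{-1}s_H\le2k .
$$
Let $u_1$ be the unit vector along the component of $g_*$ orthogonal to $(g_j)_{j\in H}$, and set $u=u_0+\sqrt{2k-q}\,u_1$. Then $\|u\|^2=2k$.

Replace $g_j$ by $g_j\pm\xi s_ju$ for $j\in H$. This changes $W_H$ into $W_H+\eta_\pm s_Hs_H^T$. Give this move the weight
$$
J_0^\pm=(1+\eta_\pm q)^{(D-|H|-1)/2}\exp(-D|H|\eta_\pm/2),
$$
which is the ratio of the Wishart densities at the new and old Gram matrices. If $H$ is empty, nothing moves and $J_0^\pm=1$.

Consider the law of the moved vectors under the weight $J_0^\pm\mathbf 1\{W_H\succeq I/2\}$. It is invariant under orthogonal transformations of $\mathbb R^D$, and its Gram marginal is dominated by the Wishart law. Averaging a function of the vectors over these transformations gives a function of their Gram matrix. Hence this weighted law is dominated by the original law of $(g_j)_{j\in H}$. Also, $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, so
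$$
\log(J_0^+J_0^-)\ge-\tfrac12Dk(\eta_++\eta_-)-\tfrac12D(\eta_+^2+\eta_-^2)q^2\ge-38Dk^2\xi^2. \tag{A.12}
$$

The edges with a light endpoint are treated by the later layers. Define matrices $F^H$ and $K$ whose rows in $H$ vanish and whose entries for $i\notin H$ are
$$
F^H_{ij}=\begin{cases}s_is_j,&j\in H,\\ s_is_j/2,&j\notin H,\end{cases}
\qquad K_{ij}=s_j\langle u,g_i\rangle\mathbf 1\{j\in H\}.
$$
Let $\Lambda^\pm=\Pi_E(\eta_\pm F^H\mp\xi K)$.

On $\mathcal G$, the vector $u$ is a combination of $(g_j)_{j\in H\cup\{*\}}$ whose coefficient vector has squared norm at most $4k$. For any set $V$ of at most $k$ light vertices, it follows that
$$
\sum_{i\in V}\langle u,g_i\rangle^2\le4k\delta_0^2\le k .
$$
Thus each row of $K$ has norm at most $k$. Splitting the light neighbors of each heavy vertex into groups of size at most $k$ gives
$$
\|\Pi_EK\|_F^2\le\sum_{j\in H}k\lceil\deg(j)/k\rceil\le4N .
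$$
The rows of $\Pi_EF^H$ have norm at most $\sqrt k$, and $\|\Pi_EF^H\|_F^2\le N$. Consequently,
$$
\|\Lambda_i^\pm\|\le4\xi k,\qquad\|\Lambda^\pm\|_F^2\le25\xi^2N\le\tfrac{25}2\xi^2k^2. \tag{A.13}
$$
In particular, $\Lambda^\pm$ is $(E,1)$-admissible.

Let $T^\pm$ consist of the move of layer $0$ together with the move for $\Lambda^\pm$, and let $J^\pm=J_0^\pm J_1(\Lambda^\pm)$. By construction, $\Xi(T^\pm\omega)=\Xi(\omega)+\eta_\pm ss^T$ on every edge of $E$. Apply (A.3) with layer $0$ fixed, and then the domination proved above. For every $f\ge0$ that does not depend on $g_*$, this gives
$$
\mathbb E[f(T^\pm\omega)J^\pm\mathbf 1_{\mathcal G}]\le\mathbb Ef. \tag{A.14}
$$

**Step 6: Conclusion.** Use Steps 2–4 for the algorithm $\mathcal A'(\cdot)=\mathcal A(\cdot+\eta_+ss^T)$. Evaluate $H$ and $J^\pm$ at its graph $E(\omega)$.

Apply (A.8) with $r=1$, $t=kw$ and $M=-\sqrt{w/(kD)}\,F^{H'}$, for each of the at most $(m+1)^k$ sets $H'$ with $|H'|\le k$. The exceptional probabilities add up to at most $1/m$. For $H'=H$ the matrix $\Pi_EM$ is admissible, and $4D\|\Pi_EM\|_F^2\le2kw$. By (A.11), there is an event $\mathcal E\subset\mathcal G_1$ of probability at least $1-(\bar r+1)/m$ on which
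$$
\Theta_1(\Pi_EF^H)\ge-3k\sqrt{kwD}\ge-3kD .
$$
Since $\Lambda^++\Lambda^-=4k\xi^2\Pi_EF^H$, the bounds (A.7), (A.12) and (A.13) show that on $\mathcal E$,
$$
\log(J^+J^-)\ge-(38+12+100)Dk^2\xi^2=-0.01. \tag{A.15}
$$

We now sum (A.14) over graphs as in Step 2, including the output of the algorithm in the indicator $f$. For $o\in\{0,1\}$ this gives
$$
\mathbb E[J^\pm\mathbf 1_{\mathcal E}\mathbf 1\{\mathcal A'(\Xi)=o\}]\le\mathbb P\{\mathcal A'(\Xi-\eta_\pm ss^T)=o\}.
$$
Here $\mathcal A'(\Xi-\eta_+ss^T)=\mathcal A(\Xi)$ and $\mathcal A'(\Xi-\eta_-ss^T)=\mathcal A(\Xi+\eta ss^T)$. Hence the sum in the proposition is at least
$$
\pi:=\mathbb E[\min(J^+,J^-)\mathbf 1_{\mathcal E}].
$$
The same inequality gives $\mathbb E[J^\pm\mathbf 1_{\mathcal E}]\le1$, so $\mathbb E[\max(J^+,J^-)\mathbf 1_{\mathcal E}]\le2-\pi$. By the Cauchy–Schwarz inequality and (A.15), for large $m$,
$$
\pi(2-\pi)\ge\big(\mathbb E[\sqrt{J^+J^-}\,\mathbf 1_{\mathcal E}]\big)^2\ge e^{-0.01}\,\mathbb P(\mathcal E)^2\ge0.98 .
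$$
Therefore $\pi\ge1-\sqrt{0.02}>0.85$. ∎

### A.5. Proof of Theorem 4.1

For the first term, take $S=\{0,1\}$, $\kappa(x,y)=\mathbf 1\{x=y\}$ and $P=\mathrm{Ber}(1/2)$. Compare $Q=P$ with $Q=\mathrm{Ber}(1/2+t)$, where $t=1/(4\sqrt n)$. In the second case the MMD is $\sqrt2\,t$. The Kullback–Leibler divergence of the second law of the data from the first is at most $4nt^2=1/4$. By Pinsker's inequality, the errors of any test sum to more than $1/2$. So $\rho(n,N)\ge cn^{-1/2}$.

For the second term, take $S=\{1,\dots,m\}$ with $m=m_0n^2$, where $m_0$ is a large even constant. Let $s$ be a uniformly random sign vector with $\sum_is_i=0$, independent of $\omega$, and put $B=2\bar r+2$. Define $\kappa_0(i,i)=\kappa_1(i,i)=1$ and, for $i\ne j$,
$$
\kappa_0(i,j)=\Xi_{ij}/B,\qquad\kappa_1(i,j)=(\Xi_{ij}+\eta s_is_j)/B .
$$
Under the null, the kernel is $\kappa_0$ and $P=Q$ is uniform on $S$. Under the alternative, the kernel is $\kappa_1$, and $P$ and $Q$ are uniform on $\{i:s_i=1\}$ and $\{i:s_i=-1\}$ respectively.

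We first check that these are valid instances with high probability. Since $\mathbb E\|G\|_F^2\le1/m$, the event $\mathcal G\cap\{\|G\|_{\rm op}\le1\}$ has probability at least $1-2/m$. On this event $W^r_{ii}\le3/2$, and so
$$
B\kappa_1-\eta ss^T=\sum_{r<\bar r}W^r+G+\operatorname{diag}\Big(B-\eta-\sum_{r<\bar r}W^r_{ii}\Big)\succeq0 .
$$
The same computation with $\eta=0$ applies to $\kappa_0$. Thus both are kernels with unit diagonal, and $\mathrm{MMD}(P,Q)^2\ge4\eta/B$ under the alternative.

Under either hypothesis, the $2n$ observations are distinct with probability at least $1-2/m_0$. Given this event, they form a uniformly random sequence of distinct points, independent of $\omega$. Under the null we may generate a dummy $s$ from the conditional law of $s$ given the observations under the alternative.

Now fix the observations, $s$, and the internal randomness of a test with budget $N$. Extend the test arbitrarily, within its budget, to arrays that are not kernels. It is then an algorithm in the sense of Proposition A.2. Averaging, and discarding the invalid instances, we find that its worst-case errors at $\varepsilon=2\sqrt{\eta/B}$ sum to at least
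$$
0.85(1-2/m_0)-4/m>1/2 .
$$
Since $B\le C\log\log m$,
$$
\rho(n,N)\ge2\sqrt{\eta/B}\ge cN^{-3/8}(\log n)^{-3/2}.
$$
Combining the two bounds proves the theorem. ∎

## References

[1] Backurs, A., Indyk, P., Musco, C. and Wagner, T. (2021). Faster kernel matrix algebra via density estimation. *ICML*.

[2] Bilu, Y. and Linial, N. (2006). Lifts, discrepancy and nearly optimal spectral gap. *Combinatorica* 26.

[3] Blom, G. (1976). Some properties of incomplete $U$-statistics. *Biometrika* 63.

[4] Brennan, M., Bresler, G. and Huang, B. (2021). De Finetti-style results for Wishart matrices: combinatorial structure and phase transitions. Preprint.

[5] Bubeck, S., Ding, J., Eldan, R. and Rácz, M. Z. (2016). Testing for high-dimensional geometry in random graphs. *Random Structures Algorithms* 49.

[6] Carrell, A. M., Gong, A., Shetty, A., Dwivedi, R. and Mackey, L. (2025). Low-rank thinning. *ICML*.

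[7] Chatalic, A., Letizia, M., Schreuder, N. and Rosasco, L. (2025). An efficient permutation-based kernel two-sample test. Preprint.

[8] Chen, X. and Kato, K. (2019). Randomized incomplete $U$-statistics in high dimensions. *Ann. Statist.* 47. arXiv:1712.00771.

[9] Choi, I. and Kim, I. (2024). Computational-statistical trade-off in kernel two-sample testing with random Fourier features. Preprint.

[10] Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, Vol. I.

[11] Domingo-Enrich, C., Dwivedi, R. and Mackey, L. (2023). Compress then test: powerful kernel testing in near-linear time. *AISTATS*.

[12] Giles, M. B. (2008). Multilevel Monte Carlo path simulation. *Oper. Res.* 56.

[13] Gretton, A., Borgwardt, K. M., Rasch, M. J., Schölkopf, B. and Smola, A. (2012). A kernel two-sample test. *J. Mach. Learn. Res.* 13.

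[14] He, S. (2026). Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682.

[15] Leung, D. (2024). Berry–Esseen theorems for the asymptotic normality of incomplete $U$-statistics with Bernoulli sampling. arXiv:2406.05394.

[16] Meyer, R. A., Musco, C., Musco, C. and Woodruff, D. P. (2021). Hutch++: optimal stochastic trace estimation. *SOSA*.

[17] Pfister, C.-E. (1981). On the symmetry of the Gibbs states in two dimensional lattice systems. *Comm. Math. Phys.* 79.

[18] Schrab, A., Kim, I., Guedj, B. and Gretton, A. (2022). Efficient aggregated kernel tests using incomplete $U$-statistics. *NeurIPS*.

[19] Shekhar, S., Kim, I. and Ramdas, A. (2022). A permutation-free kernel two-sample test. *NeurIPS*.

[20] Strohmer, T. and Vershynin, R. (2009). A randomized Kaczmarz algorithm with exponential convergence. *J. Fourier Anal. Appl.* 15.

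[21] Tolstikhin, I., Sriperumbudur, B. K. and Schölkopf, B. (2016). Minimax estimation of maximum mean discrepancy with radial kernels. *NeurIPS*.

[22] Zaremba, W., Gretton, A. and Blaschko, M. (2013). B-test: a non-parametric, low variance kernel two-sample test. *NeurIPS*.
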